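\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\makeatletter\let\c@equation\c@subsection\makeatother
\renewcommand{\theequation}{\thesubsection}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cC}{\mathcal C}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\DeclareMathOperator{\vol}{vol}

\title{Counting connected essential surfaces\\ in knot exteriors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Dunfield, Garoufalidis, and Rubinstein conjectured that the number of closed connected essential surfaces of genus at most $g$ in a hyperbolic 3-manifold is either bounded or asymptotic to $cg^s$ for an integer $s$. We prove this for the exterior of every hyperbolic knot or link in $S^3$, and more generally for the manifolds they consider that embed in an integer homology sphere. The result is a 3-dimensional counterpart of Mirzakhani's count of simple closed curves. We show that the connected surfaces lie in finitely many rational polyhedra in normal coordinates and have positive density in each. The proof combines a version of the Rips machine for integer interval isometries with the dynamics of the Teichm\"uller flow.
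\end{abstract}

\tableofcontents

\section{Introduction}

A compact irreducible atoroidal 3-manifold $M$ has finitely many isotopy classes of closed connected essential surfaces of each genus $g$. Their number $a_M(g)$ is one of the most basic quantities attached to $M$, yet little is known about how it depends on $g$. For the exterior of the Conway knot, Dunfield, Garoufalidis, and Rubinstein \cite{DGR} found that the sequence, starting from $g=2$, is
\[
6,\ 9,\ 24,\ 37,\ 86,\ 87,\ 208,\ 220,\ 366,\ 386,\ 722,\ 602,\ \dots
\]
and no formula for it is known. They proved that the count becomes quasi-polynomial if disconnected surfaces are included. For connected surfaces, computations on thousands of manifolds led them to conjecture \cite[Conjecture 8.9]{DGR} that
\[
\bar a_M(n)=\sum_{g\le n+1}a_M(g)
\]
is either bounded or asymptotic to a multiple of an integer power of $n$. We prove this conjecture for all hyperbolic knots and links.

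\subsection{Main results}
We use the terminology of \cite[\S2]{DGR} for 3-manifolds and normal surfaces. All 3-manifolds are connected, and all surfaces in them are closed and embedded.

\begin{theorem}\label{thm:main}
Let $M$ be a compact orientable 3-manifold that is irreducible, $\partial$-irreducible, atoroidal, and acylindrical. Assume that $H_1(\partial M;\Z)\to H_1(M;\Z)$ is onto. Then either $a_M(g)=0$ for all large $g$, or there are an integer $s\ge1$ and a constant $c>0$ with
\[
\lim_{n\to\infty}\bar a_M(n)/n^s=c.
\]
\end{theorem}

By Mayer--Vietoris, the homological condition holds whenever $M$ embeds in an integer homology sphere. Thus we have:

\begin{corollary}
Conjecture 8.9 of \cite{DGR} holds for the exterior of every hyperbolic knot or link in $S^3$, and for every hyperbolic integer homology sphere.
\end{corollary}

Theorem~\ref{thm:main} comes from a description of where the connected surfaces lie. Given a set $\cC\subset\Z^m$, call a rational polyhedron $P\subset\R^m$ of dimension $d$ \emph{good} if the measures
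\begin{equation}\label{eq:good}
\frac1{n^d}\sum_{x\in\cC\cap P}\delta_{x/n}
\end{equation}
converge, against compactly supported continuous functions, to a nonzero measure as $n\to\infty$. A point of $\cC$ is good, with $d=0$. In general, the limit is bounded above by a multiple of $d$-dimensional Lebesgue measure on the recession cone of $P$.

\begin{theorem}\label{thm:structure}
Let $M$ be as in Theorem~\ref{thm:main}. For a suitable triangulation, one can choose a normal representative of each isotopy class of connected essential surfaces so that the set $\cC$ of their normal coordinates is covered by finitely many good polyhedra.
\end{theorem}

The exponent $s$ is therefore the least integer such that $\cC$ lies in finitely many affine subspaces of dimension $s$. The conjecture in \cite{DGR} is stated under a weaker hypothesis than our homological one, and we discuss the difference in Section~\ref{sec:whither}.

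\subsection{Motivation and broader context}
The model for Theorem~\ref{thm:main} is Mirzakhani's theorem \cite{Mir} that a definite positive proportion of the multicurves on a hyperbolic surface are connected. In dimension three, the number of all essential surfaces with $\chi\ge-2n$ is asymptotic to $c'n^d$ \cite[Corollary 1.6]{DGR}, and Ellefsen \cite{Ell} has identified $d$ with the dimension of a space of measured laminations. So Theorem~\ref{thm:main} shows that the probability that an essential surface is connected has a limit. Here, however, there is no infinite mapping class group to exploit, and the data in \cite{DGR} suggest that the limit is often zero. The main difficulty is to count the connected surfaces when they are rare.

The conjecture was previously known in cases where $a_M(g)$ can be found exactly. Lee treated the exterior of $K13n586$ \cite{Lee1} and the manifold $o9_{41176}$ \cite{Lee2}, and Basilio \cite{Bas} a family of Montesinos knots with four rational tangles. Each of these answers is expressed by Euler's totient function. A conditional result for sequences of similar form is \cite[Lemma 8.10]{DGR}. For general hyperbolic $M$, Lackenby and Tsvietkova \cite{LT} bound the number of essential surfaces of a fixed genus in terms of volume.

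\subsection{The key ideas behind Theorem~\ref{thm:main}}
As in Agol--Hass--Thurston \cite{AHT}, the components of a normal surface are the orbits of a finite set of isometries between integer intervals. We package these isometries as a weight on a 2-complex $X$, and our hypothesis on $M$ becomes $H_1(X;\Z)=0$. It suffices to show that every sequence of connected weights has a subsequence in a good polyhedron.

Given a sequence, we rescale it to converge to a real weight and simplify $X$ by moves in the style of Makanin and Rips \cite{Mak,BF,GLP}. Because $H_1(X)=0$, one of two things happens. We may find a generic real weight whose orbits are dense, and then a positive proportion of all weights are connected. Otherwise we find an annulus that separates $X$ and along which we can twist freely. In that case we cut along the annulus and repeat at the next scale.

After finitely many steps, either a part of $X$ has no effect on connectivity and can be removed by induction, or the unbounded part of the sequence consists of curves and boundedly many arcs on a union of spheres. We count the latter using the Teichm\"uller flow.

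Section~\ref{sec:reduction} reduces the problem to 2-complexes, Section~\ref{sec:flexible} gives criteria for dense orbits, Section~\ref{sec:annuli} finds the annuli, and Section~\ref{sec:density} does the counting.

\section{Background and conventions}

\subsection{Systems}\label{sec:systems}
A \emph{system} $X$ consists of a finite graph $\Gamma$ and finitely many \emph{equations} $\alpha=\beta$. Here $\alpha$ and $\beta$ are nonempty edge paths, with backtracking allowed, that have the same initial vertex and the same terminal vertex. A bar denotes reversal. We also write $X$ for the 2-complex obtained by attaching a disk to $\Gamma$ along each $\alpha\bar\beta$. We call $X$ \emph{acyclic} if it is connected and $H_1(X;\Z)=0$; nothing is assumed about $H_2$. In an acyclic system, an edge that occurs an even number of times in every equation separates $\Gamma$, because its indicator function is a mod 2 cocycle.

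For a real function $x$ on the unoriented edges, let $x(\alpha)$ be the sum of its values along $\alpha$. Let $V_X$ be the space of $x$ with $x(\alpha)=x(\beta)$ for every equation, $\Lambda_X$ its lattice of integer points, and $C_X$ its cone of nonnegative points. Elements of $C_X$ are \emph{weights}. All our systems will have a positive weight. A weight is \emph{generic} if it lies in no proper rational subspace of $V_X$.

\subsection{Leaves}
A weight $x$ makes each edge $e$ an interval of length $x(e)$, and each equation an isometry between its two sides. A \emph{corner} is a place where a side of an equation meets a vertex. The corners of both sides cut an equation into \emph{bands}, which are isometries between open subintervals of edges. Join each point by an \emph{arc} to its image under each band. The components of the resulting graph are the \emph{leaves}.

A \emph{word} is a composition of bands and their inverses. It is defined on an open interval and has the form $t\mapsto\pm t+p(x)$, where $p$ is an integral linear functional on $V_X$. It persists for nearby weights, with nearby domain. This formula also shows that leaves have polynomial growth. A word from an edge to itself is a \emph{translation} or a \emph{reflection} according to its sign.

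A point is \emph{accessible} if its leaf contains a point lying opposite a corner. It is \emph{singular} if it is accessible or fixed by a reflection, and \emph{regular} otherwise. Singular points have coordinates in the $\Q$-span of the $x(e)$. A loop in a regular leaf gives a translation with $p(x)=0$. We call the functional $p$, which need not be zero, the \emph{holonomy} of the loop.

\subsection{Blocks}\label{sec:blocks}
We use Imanishi's theorem, in the form of \cite[Theorem 3.1]{GLP}. After deleting finitely many singular points, the edges decompose into finitely many invariant sets, each a finite union of open intervals. We call these \emph{blocks}. A block is either a \emph{family} of parallel finite regular leaves, or is \emph{minimal}, meaning that each of its leaves is dense in it. The theorem applies to any finite set of isometries between intervals, and so also when parts of the bands have been removed. A weight is \emph{minimal} if it has just one block and that block is minimal.

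Let $U$ be a minimal block. The orbit of any one-sided neighborhood germ in $U$ is infinite, since otherwise nearby leaves would be finite. It passes through only finitely many ends of bands, so it contains a dense leaf. This has two consequences. First, accessible points are dense in $U$. Second, by compactness, $U$ is \emph{recurrent}: for any interval $J\subset U$, finitely many words carry all but finitely many points of $U$ into $J$.

If $W$ is the smallest rational subspace containing a weight $w$, then any rational linear relation among the $w(e)$ holds on all of $W$. So any given finite pattern of coincidences among singular points persists for weights in $W$ near $w$. In particular, the blocks persist as invariant sets, and the families remain families.

\subsection{Integer weights}\label{sec:integer}
An integer weight divides the edges into unit intervals, and the bands generate an equivalence relation on these. The classes are its \emph{components}, and the weight is \emph{connected} if there is exactly one. A component is \emph{two-sided} if no word maps one of its unit intervals to itself by a reflection.

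Counting the unit intervals of a component in each edge gives a weight, for which we use the same symbol. Suppose all components are two-sided and their distinct weights are $F_1,\dots,F_r$. Then $\sum m_jF_j$ is obtained by changing the lengths of the unit intervals, and for integers $m_j\ge0$ its components are $m_j$ parallel copies of each $F_j$. Hence the $F_j$ are linearly independent, and $r$ is at most the number of edges.

For a translation or reflection $t\mapsto\pm t+p(x)$, the number $p(x)$ is congruent mod 2 to the length of a closed edge path. Every $x\in\Lambda_X$ is a mod 2 cocycle, so if $X$ is acyclic then
\begin{equation}\label{eq:parity}
p(x)\in2\Z\quad\text{for all }x\in\Lambda_X.
\end{equation}
In that case, reflections fix integer points and all components are two-sided.

\subsection{Annuli}\label{sec:annulusdef}
An \emph{annulus} is an equation $\alpha y=y\beta$, with $\alpha$ and $\beta$ nonempty, in which $y$ is an edge that has no other occurrence in the system. Its \emph{width} is $x(\alpha)=x(\beta)$. The \emph{twist} $x(y)$ is unconstrained, and the effect of the equation on leaves is to glue the circle $\alpha$ to the circle $\beta$ with a rotation by $x(y)$.

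If $X$ is acyclic, then deleting the annulus and its twist edge $y$ leaves two connected systems, the \emph{sides} $X_1\supset\alpha$ and $X_2\supset\beta$. The group $H_1(X_1)\oplus H_1(X_2)$ is generated by $([\alpha],-[\beta])$. We may therefore always label the sides so that
\begin{equation}\label{eq:sides}
H_1(X_1)\text{ is finite and }H_1(X_2)\text{ is generated by }[\beta].
\end{equation}
If $H_1(X_2)$ is infinite, then $X_1$ is acyclic. The \emph{ends} of a component of an integer weight on $X_1$ or $X_2$ are the unit intervals of the circle $\alpha$ or $\beta$ that it occupies.

\section{From surfaces to systems}\label{sec:reduction}

For a system $X$, the word \emph{good} will refer to the set of its connected integer weights. The main technical result of this paper is:

\begin{theorem}\label{thm:systems}
The connected weights of an acyclic system $X$ are covered by finitely many good polyhedra in $C_X$.
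\end{theorem}

We prove it in Section~\ref{sec:density}. First we deduce the results of the introduction.

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
Let $\cT$ be a triangulation of $M$ if $M$ is closed, and otherwise a $\partial$-efficient ideal triangulation as in \cite[\S4.9]{DGR}. Our hypothesis says that the underlying space of $\cT$ has $H_1=0$, and it implies that all surfaces in $M$ are orientable \cite[Proposition 2.4]{DGR}.

An \emph{lw-surface} is an incompressible normal surface that meets the edges of $\cT$ as few times as possible in its isotopy class. The \emph{carrier} of a normal surface is the cone of nonnegative solutions of the matching equations that use only its disk types. We need two results of Tollefson \cite[Theorem 4.2 and Corollary 4.3]{Tol}; see \cite[\S3, \S4.9, and Lemma 4.10]{DGR} for the present setting.
\begin{enumerate}
\item Every surface in the carrier of an essential lw-surface is an essential lw-surface.
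\item If $G+H$ is an lw-surface and $G'$ is an lw-surface isotopic to $G$, then $G'+H$ is defined and is isotopic to $G+H$.
\end{enumerate}

Fix a real linear functional $f$ that is injective on integer normal coordinates. From each isotopy class of connected essential surfaces, choose the lw-surface that minimizes $f$, and let $\cC$ be the set of these. Suppose $F\in\cC$ and $G$ is a connected surface in its carrier, so that $mF=G+H$ for some $m$ and $H$. If $G\notin\cC$, let $G'\in\cC$ be isotopic to it. Then $G'+H$ is an lw-surface consisting of $m$ surfaces isotopic to $F$, and one of them has smaller $f$ than $F$. This is impossible. Thus $\cC$ is exactly the set of connected surfaces in a finite union of carriers.

It remains to realize each carrier as $C_X$ for an acyclic system. In each tetrahedron, take the tree dual to the four triangle types and one quadrilateral type, using the type that occurs in the carrier if there is one. The three vertices of a face span a tripod in this tree. For each pair of glued faces, impose three equations matching the legs of the two tripods, and identify the endpoints of matched legs. Integer weights on this system are normal surfaces, and the two meanings of \emph{component} agree.

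A 1-cocycle on this system, with any coefficients, induces a 1-cocycle on $\cT$. That cocycle is the coboundary of a function on the vertices of $\cT$. The function extends to a primitive on each tree, and the equations show that these primitives agree at the centers of matched tripods. So the system is acyclic. It stays acyclic when we contract the edges whose disk types do not occur in the carrier. Now apply Theorem~\ref{thm:systems}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assume $\cC$ is infinite, and let $s\ge1$ be the largest dimension of the polyhedra just constructed. Those of smaller dimension, and the intersections of those with different affine hulls, have $O(n^{s-1})$ lattice points of norm at most $n$.

Consider the $s$-dimensional polyhedra with a given affine hull. Near an interior point of the recession cone of one of them, the measure \eqref{eq:good} for their union agrees for large $n$ with the measure for that one. The boundaries of the recession cones carry no mass in the limit. Hence $n^{-s}\sum_{x\in\cC}\delta_{x/n}$ converges to a nonzero measure $\mu$, which is homogeneous of degree $s$.

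Euler characteristic is linear in normal coordinates. It is negative on each of our carriers away from the origin, since $M$ is atoroidal. Therefore $\bar a_M(n)/n^s\to\mu\{\chi\ge-2\}$, which is finite and positive.
\end{proof}

\section{Flexible systems}\label{sec:flexible}

Call a system \emph{flexible} if it has a generic minimal weight. We will see in Theorem~\ref{thm:flexible} that $C_X$ is good whenever $X$ is acyclic and flexible. This section gives three ways to recognize flexibility, namely Lemmas~\ref{lem:vortex}, \ref{lem:annulus}, and~\ref{lem:fold}.

\subsection{Rooted weights}
Given a set $Z$ of edges, call a weight \emph{rooted} if each of its blocks meets $Z$. By Section~\ref{sec:blocks}, a generic weight has a neighborhood in which either all weights are rooted or none is. The next lemma is what lets us pass from integer weights to generic ones.

\begin{lemma}\label{lem:rooted}
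In any system, every positive rooted weight is a limit of generic rooted weights.
\end{lemma}

\begin{proof}
Among the rooted weights in a small open neighborhood of the given one, choose $w$ so that the smallest rational subspace $W$ containing it has maximal dimension. Finitely many words carry all points outside a finite subset $S$ of the closed edges into $Z$. Hence all weights in $W$ near $w$ are rooted. We must show that each $v\in\Lambda_X$ lies in $W$.

Consider $w+\epsilon v$, where $\epsilon>0$ is small and outside the $\Q$-span of the $w(e)$. Its regular leaves that miss $Z$ lie within $O(\epsilon)$ of $S$. The bands act on the intervals $(s+j\epsilon,\,s+(j+1)\epsilon)$, for $s\in S$ and bounded $j\in\Z$, in a pattern that does not depend on $\epsilon$. So these leaves fill out a fixed collection of such intervals, say $\mu(s)$ of them at $s$. Since the collection is invariant, $\mu$ is \emph{balanced}: at each position along each equation for $w$, the two sides carry the same total mass.

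Let $[\mu]$ be the vector of total masses on the edges. Deleting the intervals gives the rooted weight $w+\epsilon(v-[\mu])$, so $v-[\mu]\in W$ by maximality. In the same way, there is a balanced $\mu'$ with $-v-[\mu']\in W$. Then $\nu=\mu+\mu'$ is balanced and $[\nu]\in W$.

Now insert an interval of length $\epsilon\nu(s)$ at each point $s$. This produces the weight $w+\epsilon[\nu]$, and the inserted intervals form an invariant set that misses $Z$. But this weight lies in $W$ and so is rooted. Hence $\nu=0$, so $\mu=0$ and $v\in W$.
\end{proof}

\subsection{Vortices}
A \emph{vortex} of a weight $x$ consists of intervals $J\subset I$ in an edge and two translations $f$ and $g$, with linearly independent functionals $p$ and $q$, such that
\[
f\text{ is defined on }I,\qquad g\text{ maps }J\text{ into }I,\qquad |J|>|p(x)|.
\]
Having a vortex is an open condition on $x$. If $p(x)\neq0$, then the quotient of $I$ by $f$ is the circle $\R/p(x)\Z$, and $g$ induces the full rotation of this circle by $q(x)$. This is the mechanism behind the periodic mergers of \cite{AHT}.

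\begin{lemma}\label{lem:vortex}
If a connected positive integer weight on $X$ has a vortex, then $X$ is flexible.
\end{lemma}

\begin{proof}
Subdivide so that a closed interval inside $I$ becomes an edge $Z$. The weight is rooted at $Z$. Lemma~\ref{lem:rooted} gives a nearby generic rooted weight, and it remains generic when the subdivision is forgotten. For this weight $q/p$ is irrational, so $Z$ lies in one minimal block. As the weight is rooted, there are no other blocks.
\end{proof}

Weights without a vortex behave like the nonhomogeneous systems of \cite{GLP,Gab}:

\begin{lemma}\label{lem:novortex}
Suppose a weight $w$ has no vortex.
\begin{enumerate}
\item[(a)] If a segment is removed at each end of each band, then all leaves become finite.
\item[(b)] Every loop in a regular leaf of a minimal block has zero holonomy.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose the removed segments have length at least $\delta$ and a minimal block remains. Let $t$ be a point of that block. Every path from $t$ in its remaining leaf gives a word defined on $(t-\delta,t+\delta)$. Composing two such words gives arbitrarily small nonzero translations defined on $(t-\delta/2,t+\delta/2)$. Their lengths lie in a finitely generated group, so they are not all commensurable, and two of them form a vortex. This proves (a).

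For (b), a loop with holonomy $p\ne0$ gives a translation $f$ on an interval $I$, with $p(w)=0$. By minimality, some translation $g$ with $q(w)\ne0$ maps a subinterval of $I$ into $I$. Then $f$ and $g$ form a vortex.
\end{proof}

\subsection{Twisting}
The other two criteria use an irrational twist, in the spirit of Keane's minimality theorem \cite{Kea}. We need two preliminary lemmas.

Fix a weight on a connected system $Y$, and an edge path $\gamma$. Different passes of $\gamma$ through the same point count as different points of $\gamma$, related by the empty word. A regular point of $\gamma$ is \emph{monotone} if no word carries it to a point of $\gamma$ while reversing the direction of $\gamma$.

\begin{lemma}\label{lem:monotone}
If a block contains one monotone point, then all its regular points on $\gamma$ are monotone. There are a homomorphism $\omega\colon H_1(Y)\to\R$ and a function $\phi$ from the graph of $Y$ to $\R/\omega(H_1(Y))$, constant on leaves, whose increase along any part of $\gamma$ is the measure of the monotone points in that part. If $\gamma$ is closed, then $\omega[\gamma]$ is the total measure of its monotone points.
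\end{lemma}

\begin{proof}
Suppose a word reverses the direction of $\gamma$ on an interval in some block. In a family, the same word applies to every leaf. In a minimal block, every regular point can be carried into that interval. In both cases, composing with this word if necessary shows that no point of the block is monotone.

So $\gamma$ orients the blocks that contain monotone points, and the bands preserve this orientation. Signed length in these blocks is a real cocycle on $Y$. Take $\omega$ to be its class and $\phi$ its primitive.
\end{proof}

\begin{lemma}\label{lem:drift}
Let $z$ be a circle or open interval that runs along edges and meets every block of a weight $w$. Let $\ell\colon z\to\Q$ be a function and let $\ell_1\ne\ell_2$. Suppose that for $k=1,2$, each $t\in z$ with $\ell(t)\ne\ell_k$ is carried to a point $t'$ with
\[
\ell(t')=2\ell_k-\ell(t)
\]
by a local isometry of $z$ that keeps regular points in their leaves. Then $w$ is minimal.
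\end{lemma}

\begin{proof}
No nonempty finite subset of $z$ is invariant under these local isometries. Indeed, reflecting $\ell(t)$ in whichever of $\ell_1$ and $\ell_2$ is farther from it strictly increases its distance from $(\ell_1+\ell_2)/2$. Therefore no family meets $z$, and no point of $z$ has different blocks on its two sides.
\end{proof}

Below, a weight on a side of an annulus is called rooted if it is rooted at the edges of $\alpha$ or $\beta$. The restrictions of a connected positive weight to the two sides are rooted.

\begin{lemma}\label{lem:annulus}
Let $\alpha y=y\beta$ be an annulus in an acyclic system $X$. Suppose each side $X_k$ has a positive rooted integer weight $u_k$, and that $u_k$ has a two-sided component $F_k$ with $m_k$ ends. If $m_2\ge2$ and $\max(m_1,m_2)\ge3$, then $X$ is flexible.
\end{lemma}

\begin{proof}
For large $N$, the weight $u_k+NF_k$ is rooted, and the ends of $F_k$ become $m_k$ intervals that are matched with each other by words. Between them are gaps whose total length is a fraction $O(1/N)$ of the circle. By Lemma~\ref{lem:rooted}, we can perturb and rescale these two weights to get a generic weight $w$ on $X$ that is rooted on both sides and still has these features. We may choose its twist $\theta$ in any given open set.

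Let $z$ be the circle obtained by identifying $\alpha$ with $\beta$, parametrized along $\beta$. Let $\ell\colon\R\to\Q$ be a $\Q$-linear map with $\ell(\theta)=1$ that vanishes on the lengths of all other edges. It descends to $z$. Put $\ell_1=-1$ and $\ell_2=0$. A point with $\ell\ne\ell_k$ is regular for $X_k$. A word of $X_k$ from $z$ to itself preserves $\ell$ if it preserves direction, and otherwise sends $\ell$ to $2\ell_k-\ell$.

By \eqref{eq:sides} and Lemma~\ref{lem:monotone}, the path $\alpha$ has no monotone points. The same two facts show that if two points of $\beta$ lie in one leaf of $X_2$, then one of the two arcs between them has no monotone points. Since $m_2\ge2$, all monotone points of $\beta$ lie in a single gap $D$. To apply Lemma~\ref{lem:drift}, it remains to move $D$ off itself without changing $\ell$.

If $m_1\ge3$, then two of the intervals of $F_1$ are matched by a word that preserves direction. Choose $\theta$ so that $D$ lies in one of them, and use that word.

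Otherwise $m_2\ge3$, so a word $g$ of $X_2$ translates an interval $I$ of $F_2$ to another one, say by $\tau$. Crossings with $F_1$ define an integer cocycle on $X_1$, which vanishes on $\alpha$. So $m_1=2$, and the two intervals of $F_1$ are exchanged by a reflection $r$ of $z$. As $\theta$ varies, $r(D)$ moves around all of $z$. We can therefore arrange that $r(D)\subset I$ while $D$ and $gr(D)$ avoid the two small gaps where $r$ is undefined. Then $rgr$ translates $D$ by $-\tau$ and preserves $\ell$.
\end{proof}

The same argument works when the twist is supplied by an edge that occurs only once.

\begin{lemma}\label{lem:fold}
Suppose an acyclic system $X$ has a connected positive integer weight $x$ and an equation
\[
y\alpha\bar y=d\beta,
\]
where $\alpha$ may be empty and the edges $y$ and $d$ have no other occurrences. Suppose some word $g$ in the other equations carries a terminal segment of $\beta$ to an earlier segment of $\beta$, preserving direction, for every positive solution of those equations. Then $X$ is flexible.
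\end{lemma}

\begin{proof}
The edge $y$ separates. Deleting $y$, $d$, and the equation leaves connected systems $X_1\supset\alpha$ and $X_2\supset\beta$. Both are acyclic, since $d$ is a free face of the deleted disk. The restrictions of $x$ are rooted at $\alpha$ and at $\beta$.

Let $F$ be the component of $x|_{X_2}$ that contains the last unit interval of $\beta$. Let $K=x(\beta)+3$, and let $N$ be much larger than $K$. Using Lemma~\ref{lem:rooted}, choose a generic weight $w$ that is rooted on both $X_k$, is close to $x|_{X_2}+NF$ on $X_2$, and has $w(\alpha)<1$ and $w(d)<1$. The equation then determines $w(y)$. Let $z=(0,h)$ parametrize the equation. The two occurrences of $y$ give the reflection $r(t)=h-t$, defined outside the short central window occupied by $\alpha$.

Take a $\Q$-linear $\ell$ with $\ell(w(d))=1$ that vanishes on the lengths of edges in $X_1$ and $X_2$. Then $\ell(h)=1$ and $\ell(w(y))=1/2$. Put $\ell_1=1/2$ and $\ell_2=1$. As before, points with $\ell\ne\ell_k$ are regular for $X_k$, and reversing words of $X_k$ send $\ell$ to $2\ell_k-\ell$. The map $r$ sends $\ell$ to $2\ell_1-\ell$. Since $\alpha$ has no monotone points, the hypothesis of Lemma~\ref{lem:drift} holds for $k=1$.

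On $X_2$ the function $\phi$ is real-valued, so no monotone point of $\beta$ lies between two points of one leaf. The first end of $F$ is matched with the last, and $g$ is defined on a terminal segment of length $N$. Hence $D=(0,K)$ contains $d$ and all the monotone points of $\beta$.

It remains to move each $t\in D$ out of $D$ without changing $\ell$. If $\ell(t)=1/2$, use $r$. Otherwise, apply $gr$, followed by $r$ if $gr(t)$ is outside the window and by a reversing word of $X_1$ if it is inside. The result either lies in the window or is at least $t+N$.
\end{proof}

\section{Cutting a system into annuli}\label{sec:annuli}

In this section, we simplify a system along a sequence of connected weights. The allowed changes, called refinements, are defined in Section~\ref{sec:moves}. The goal is:

\begin{theorem}\label{thm:trichotomy}
Let $x_i$ be a sequence of connected positive integer weights on an acyclic system $X$. After passing to a subsequence and a refinement, one of the following holds.
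\begin{enumerate}
\item[(1)] The system is flexible.
\item[(2)] Some annulus has width tending to infinity, and every component of $x_i|_{X_2}$ has exactly one end.
\item[(3)] Every equation is an annulus. Each edge other than a twist edge either has constant weight, or has weight tending to infinity and occurs exactly twice in the system.
\end{enumerate}
\end{theorem}

\subsection{Refinements}\label{sec:moves}
Given a positive integer weight, we allow three moves. They are versions of the moves of Makanin and Rips \cite{Mak,BF}.

\emph{Splitting.} Given a corner inside an equation, subdivide the opposite edge at the matching point, if that point is not already a vertex. Identify the point with the vertex at the corner, and break the equation in two there. Subdivision creates new corners, so we can repeat this to split along any finite connected part of a leaf that reaches a corner. We may also split along a finite connected part of a leaf that contains a loop whose word is a reflection. In that case its points become one new vertex.

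\emph{Merging.} If an equation reads $e=e'$ for distinct edges, identify them and discard the equation.

\emph{Adding or deleting a consequence.} Suppose a word is defined on an interval, and we have split along the paths traced by both endpoints. The interval and its image are then edge paths, and we may add the equation between them. If this equation is already present and the word does not use it, we may delete it. In particular, we may delete $e=e$.

A \emph{refinement} $X'$ of an acyclic system $X$ is the result of finitely many moves. It is again acyclic, since the first two moves are quotient maps with connected fibers and the third does not change $H_1$. The position of each subdivision point is an integral linear function of the old weight; for the fixed point of a reflection, this uses \eqref{eq:parity}. So there is an injective linear map $V_{X'}\to V_X$ that takes $C_{X'}$ into $C_X$, pulls $\Lambda_X$ back to $\Lambda_{X'}$, and preserves numbers of components. In particular, it takes good polyhedra to good polyhedra.

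We always apply a bounded number of moves to each term of a sequence. After passing to a subsequence, all terms then give the same refinement.

We often use the following combination of moves. Let $T$ be a finite regular leaf for some subset of the equations, with all loops of zero holonomy, or a spanning tree of a finite regular leaf. Slide $T$ in both directions until it meets a corner or two of its points collide, the latter at the fixed point of a reflection. Split along both extreme positions and merge the intervals swept out. This \emph{collapses} the family of $T$ to a single edge.

\subsection{Limits}\label{sec:limits}
For the next three lemmas, fix the following data. Let $Y$ be obtained from an acyclic system $X$ by omitting some annuli and their twist edges. Let $u_i$ be positive integer weights on $Y$ with two-sided components, such that $|u_i|\to\infty$ and $u_i/|u_i|\to w$. Assume that $w$ has no vortex and vanishes on the edges that occur in the omitted annuli. Call an edge \emph{long} if $w$ is positive on it, and \emph{short} otherwise.

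Every word for $w$ is a word for $u_i$ when $i$ is large, and its rescaled domain converges. We describe moves in terms of $w$, but perform them on $u_i$, using the exact domains of the words for $u_i$. This is legitimate provided that each loop we collapse or use to delete an equation has zero holonomy. The discrepancies are short edges, which we leave in the system. These moves do not create a vortex, and the omitted equations remain annuli. We pass to subsequences freely.

\begin{lemma}\label{lem:spiral}
Suppose $w$ has a family, and no two components of $u_i$ have the same weight. Then some refinement has a new annulus.
\end{lemma}

\begin{proof}
Let $T$ be a leaf of the family. Two loops in $T$ with independent holonomies would give a vortex, so the holonomies form a cyclic group, generated by some $p$. We have $p(u_i)\ne0$, since otherwise $u_i$ would have many parallel copies of $T$ as components. Say $h=p(u_i)>0$, and note that $h=o(|u_i|)$.

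Collapse a spanning tree of $T$ to an edge $e$. The remaining arcs of $T$ become bands that translate $e$ by bounded multiples $kh$, and we orient them so that $k\ge0$. Some word $f$ in these bands translates by $h$. Let $[a',b']$ be the closure of the common domain of $f$, these bands, and their inverses. It covers all but a short part of $e$. Add the consequence $[a',b'-h]=[a'+h,b']$ given by $f$.

Take a large constant $K$, and put $a=a'+Kh$ and $b=b'-Kh$. All splittings so far lie outside $[a,b]$. Split the new equation repeatedly from both ends until its middle part is
\[
[a-h,b]=[a,b+h].
\]
For each old band, the part with domain $[a-kh,b]$ is now a consequence, and we delete it. The edge $y=[a,b]$ then occurs only in the displayed equation, which is an annulus.
\end{proof}

We turn to minimal blocks. The first step of the next proof is a form of Gaboriau's theorem on independent generators \cite{Gab}. We include the argument because we need it to consist of finitely many moves.

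\begin{lemma}\label{lem:oneequation}
Let $U$ be a minimal block of $w$. After refinement, the regular leaves in $U$ are trees, and there is an equation $E$ whose long edges make up $U$ and occur in no other equation. If the long edge $e$ occurs $m(e)$ times in $E$, then
\begin{equation}\label{eq:euler}
\sum_{e\subset U} w(e)\,(m(e)-2)=0.
\end{equation}
Moreover, either $m(e)=2$ for all these edges, or the first long edges on the two sides of $E$ have $m=2$ and $m=1$.
\end{lemma}

\begin{proof}
All leaves considered are regular leaves in $U$. By Lemma~\ref{lem:novortex}(b), their loops have zero holonomy.

\emph{Step 1: making the leaves trees.} Number the ends of the bands. The \emph{depth} of an arc is its distance from the nearer end of its band. Order the arcs by decreasing depth, breaking ties by the numbering. Call an arc \emph{redundant} if its endpoints are joined by a path of earlier arcs, and call an end redundant if it has a redundant arc.

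Slide a redundant arc toward its end, along with its path. No arc of the path loses depth faster than it does, so it stays redundant, by the same word. Each arc of the path either keeps the same depth as the sliding arc and lies at an earlier end, or has depth bounded below by a positive constant.

Choose $\delta$ below all these constants. At each redundant end, split at an accessible point of depth less than $\delta$. Delete the segments so cut off as consequences, taking the ends in decreasing order. In any remaining embedded cycle, the last arc is redundant. Hence all arcs of the cycle have depth at least some fixed $\delta'>0$.

Now split the other ends at accessible points of depth less than $\delta'$. By Lemma~\ref{lem:novortex}(a), the arcs deeper than all these cuts form finitely many families, and these contain all the cycles. Collapsing them makes the leaves trees.

\emph{Step 2: finding $E$.} We claim that some end of a band has the property that removing any segment at that end makes all leaves in $U$ finite.

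Suppose that removing a segment $\sigma$ leaves a minimal block $U'\subset U$. Each arc of $\sigma$ divides its tree into two branches. If both branches meet $U'$ for one arc, then this holds for an interval of arcs. By recurrence in $U'$, each leaf of $U'$ is then joined to other leaves of $U'$ by paths of bounded length, at a coarsely dense set of points. In a tree this forces exponential growth, which is impossible. So one branch misses $U'$, and by recurrence in $U$ that branch has uniformly bounded size.

If every end had such a segment $\sigma$, then removing all of them would only cut bounded branches off infinite trees. This contradicts Lemma~\ref{lem:novortex}(a), and the claim follows.

Split off a segment at the end given by the claim, as an equation $E$ that starts at this end. Without $E$, the block $U$ consists of families, and we collapse them. Now a regular point of a long edge $e\subset U$ has valence $m(e)$ in its leaf. The first long edge on each side of $E$ has $m\ge2$, since otherwise removing a small initial segment would leave the leaves infinite.

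\emph{Step 3: shortening $E$.} Let $e$ and $e'$ be the last long edges on the two sides, with $w(e)\le w(e')$. They are distinct because the leaves are trees. Split off the terminal segment of length $w(e)$ and collapse it. This substitutes $e'=e''e$ and cancels the final $e$. Thus
\[
m(e)\ \text{ becomes }\ m(e)+m(e')-2,\qquad m(e'')=m(e'),
\]
and the sum in \eqref{eq:euler} is unchanged.

We can repeat this forever, since the leaves are infinite. Each long edge stands for a collapsed subtree, each step enlarges one of these subtrees, and the number of long edges does not increase. So the subtrees become arbitrarily large, and by Step~2 the length of $E$ tends to zero. This proves \eqref{eq:euler}.

Eventually $E$ is shorter than both of its original first long edges. Any edge with $m=1$ at that stage was created by a step with $\{m(e),m(e')\}=\{1,2\}$. If there was such a step, stop just before it and reverse $E$. If not, all $m(e)\ge2$, and so all $m(e)=2$ by \eqref{eq:euler}.
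\end{proof}

\begin{lemma}\label{lem:minimal}
Suppose $w$ has a minimal block. Then some refinement either has a new annulus, or has an equation $y\alpha\bar y=d\beta$ and a word $g$ as in Lemma~\ref{lem:fold}. The first alternative holds if all $m(e)=2$ in Lemma~\ref{lem:oneequation}.
\end{lemma}

\begin{proof}
Take $E$ from Lemma~\ref{lem:oneequation}. A long edge that occurs just twice in $X$, both times in one equation, separates the graph by Section~\ref{sec:systems}. Suppose such an edge occurs once on each side. Split at the start of the earlier occurrence and at the end of the later one. Because the edge separates, the two occurrences have the same direction, and the equation between the splittings is an annulus.

Let $y$ be a first long edge of $E$ with $m(y)=2$. By the above, we may assume that both occurrences are on the same side. They then have opposite directions, and we split off an equation
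\[
E'\colon\quad y\alpha\bar y=\beta'.
\]
If not all $m(e)$ equal 2, then after splitting off a short initial segment we have $\beta'=d\beta$, where the long edge $d$ has no other occurrence. The paths $\alpha$ and $\beta'$ lie on different sides of $y$. For the system with $E'$ removed, let $B$ be the block that contains a terminal segment of $\beta'$.

Suppose $B$ is a family whose leaves meet $\beta'$ twice. Collapse it to an edge $e$, and apply one shortening step to $E'$, whose last long edges are $\bar y$ and $e$. The shorter of these then occurs once on each side, so we get an annulus. This case always occurs if all $m(e)=2$, because the leaves are then lines that cross $E'$ with bounded gaps.

So assume that $\beta'=d\beta$ and that $B$ is not of this kind. It cannot be a family whose leaves meet $\beta'$ once, for then $B$, $y$, and $d$ would contain a finite leaf of $w$. We claim that some word carries a terminal segment of $\beta$ to an earlier segment, preserving direction.

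If $B$ is minimal, first carry a terminal segment to an interior one. If this reverses direction, it is itself a reversing word, and by density we can compose with such a word to restore the direction. If $B$ is a family, its leaves meet $\beta$ at least three times. They lie in the acyclic system $X_2$ from the proof of Lemma~\ref{lem:fold}, so they separate it, and consecutive crossings have opposite signs. The last crossing and the third from last then have the same sign. This proves the claim.

Finally, for $u_i$, split along the path traced by the terminal endpoint of the domain of this word. Split $E'$ at that endpoint, which removes at most a short piece of $\bar y$, and then at the matching point of the initial $y$. The equation keeps its form, and the word is now defined up to the end of $\beta$ for all positive weights.
\end{proof}

We can now give:

\begin{proof}[Proof of Theorem~\ref{thm:trichotomy}]
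Assume that (1) and (2) fail for all subsequences and refinements. The twists are independent coordinates, so a refinement has at most $\dim V_X$ annuli. Pass to a subsequence and refinement with as many as possible.

By Lemma~\ref{lem:annulus}, we may assume for each annulus that either its width is constant, or all components of $x_i$ on both its sides have at most two ends. Let $Y$ be obtained by omitting all the annuli, and let $u_i$ be the sum of the distinct weights of the components of $x_i|_Y$. There are boundedly many summands, and each meets the annuli boundedly often. So $u_i$ is bounded on the edges that occur in annuli. Since $x_i|_Y$ is obtained from $u_i$ by changing the lengths of unit intervals, any move for $u_i$ is also a move for $x_i$.

Suppose $u_i$ is unbounded, and pass to a projective limit $w$. We check that $w$ has no vortex. If it had one, then so would $u_i$ for large $i$, and we could enlarge $I$ and $J$ to unions of unit intervals. The condition $|J|>|p|$ then says that $J$ contains both some unit interval and its image under $f$. This remains true for $x_i$. The functionals $p$ and $q$ involve only one connected component $Y_0$ of $Y$, and they stay independent on $V_X$. Indeed, any element of $V_{Y_0}$ extends to $X$, by using a suitable multiple of $x_i$ beyond each adjacent annulus. So $x_i$ would have a vortex, and Lemma~\ref{lem:vortex} would give (1).

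We are thus in the setting of Section~\ref{sec:limits}. Lemmas~\ref{lem:spiral}, \ref{lem:minimal}, and~\ref{lem:fold} give either a new annulus or a flexible refinement, and both are contradictions. So $u_i$ is bounded. After collapsing all its components, every equation is an annulus.

Let $G_i$ be the connected graph whose vertices are the unit intervals in edges of $Y$, and whose edges record the gluings made by the annuli. Fix one annulus and contract the edges of $G_i$ that come from all the others. The resulting graph either has bounded size or is a path or a cycle. Each edge of $G_i$ survives in one of these graphs, so $H_1(G_i)$ injects into the sum of their first homology groups. Each univalent vertex also stays univalent in one of them.

Hence $G_i$ has bounded first Betti number and boundedly many univalent vertices. It therefore has boundedly many vertices of valence other than two. The valence of a unit interval is the number of occurrences of its edge, so (3) holds along a subsequence.
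\end{proof}

\section{Connected weights have densities}\label{sec:density}

This section has two main results, which handle cases (3) and (1) of Theorem~\ref{thm:trichotomy}.

\begin{theorem}\label{thm:planar}
In case (3) of Theorem~\ref{thm:trichotomy}, call the non-twist edges of constant weight \emph{fixed}. The polyhedron $P$ of all weights that agree with the $x_i$ on the fixed edges is good.
\end{theorem}

\begin{theorem}\label{thm:flexible}
If $X$ is acyclic and flexible, then $C_X$ is good.
\end{theorem}

Assuming these, we complete the proof of our main results.

\begin{proof}[Proof of Theorem~\ref{thm:systems}]
There are only countably many rational polyhedra. If no finite union of good ones covered the connected weights, then some sequence of connected weights would eventually leave each of them. So it suffices to show that every sequence $x_i$ of connected weights has a subsequence in a good polyhedron.

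We induct on $\dim V_X$. After passing to a subsequence and contracting edges of weight zero, the $x_i$ are positive. By Theorems~\ref{thm:trichotomy}, \ref{thm:planar}, and~\ref{thm:flexible}, we may assume that we are in case (2) and that $X$ is not flexible.

A two-sided component with one end gives a cohomology class on $X_2$ with value one on $\beta$. So $X_1$ is acyclic, by Section~\ref{sec:annulusdef}. The weights $x_i|_{X_1}$ are connected and $\dim V_{X_1}<\dim V_X$. By induction, a subsequence of them lies in a good polyhedron $P_1$, with limit measure $\mu_1$. We show that
\[
P=\{x\in C_X : x|_{X_1}\in P_1\}
\]
is good.

For large $i$, the connected weight $x_i|_{X_1}$ has at least three ends. Let $u$ be any positive rooted integer weight on $X_2$. The components of $2u$ are two-sided, so Lemma~\ref{lem:annulus} shows that they have one end each, and hence so do those of $u$. Consequently, an integer point $x\in P$ that is positive on $X_2$ is connected if and only if $x|_{X_1}$ is connected and $x|_{X_2}$ is rooted.

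The width $h$ takes the value one on $\Lambda_{X_2}$. Therefore $\Lambda_X$ is the product of $\Lambda_{X_1}$, the kernel of $h$ on $\Lambda_{X_2}$, and the twists. Consider the product of $\mu_1$ with Lebesgue measure on the last two factors. Since $h$ is unbounded on $P_1$, it is nonzero on the recession cone of $P_1$. So almost every point for this product measure restricts to a generic point of $V_{X_2}$, and near such a point rootedness is locally constant.

It follows that the measures \eqref{eq:good} converge to the restriction of the product measure to the weights that are rooted on $X_2$. This restriction is nonzero by Lemma~\ref{lem:rooted}.
\end{proof}

\subsection{Curves and arcs on spheres}
When there are no fixed edges, Theorem~\ref{thm:planar} is a statement about multicurves, of the kind proved by Mirzakhani \cite{Mir} and by Delecroix, Goujard, Zograf, and Zorich \cite{DGZZ}. The fixed edges make the switch conditions inhomogeneous. We deal with this using Margulis's method of counting by mixing. The device of comparing the sum of all the frequencies with the total lattice count also appears in \cite{ES}.

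\begin{proof}[Proof of Theorem~\ref{thm:planar}]
Call the non-twist edges that are not fixed \emph{free}. First subdivide each free edge into two, dividing the weight of $x_i$ about equally. This multiplies the limit measure by the product of the free edge lengths, so it suffices to treat the subdivided system.

\emph{Step 1: types.} Group the annuli that contain free edges into classes, putting two in the same class if they share a free edge. Then $P$ is the product of one polyhedron $P'$ for each class and one ray for each remaining twist.

An integer point of $P'$ defines a compact 1-manifold. It has one segment crossing an annulus for each unit of width, and these segments are joined in pairs along the free edges. Its endpoints are the unit intervals in the occurrences of fixed edges, and they form a set that does not depend on the point. The \emph{type} of the point records how the endpoints are paired, and whether the number of closed components is zero, one, or more.

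There are finitely many types. Whether an integer point of $P$ is connected depends only on its types and on the remaining twists modulo their constant widths. We may assume these data are the same for all $x_i$. So it suffices to show, for each $P'$, that the measures \eqref{eq:good} for the points of each type converge, and that the limit is nonzero for the type of $x_i$. Let $d=\dim P'$.

\emph{Step 2: flat spheres.} The recession cone of $P'$ contains a point that is positive on all its free edges, since their weights tend to infinity. Given such a point, take a flat cylinder of height one for each annulus, with the given width and twist, and glue the boundaries along the free edges. Collapsing each component of the rest of $X$ to a point gives this closed surface with finitely many points identified. So the surface has $H_1=0$ and is a sphere.

It is thus a half-translation surface $q_0$. We mark the endpoints of the free edges. There is one vertical prong $c$ at each junction between consecutive free edges on the boundary of a cylinder. Let $k_c\ge0$ be the total weight of the fixed edges at that junction.

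Slit $q_0$ along an initial segment of each prong. In each cylinder, use length $2/3$ for one prong on the bottom and one on the top, and use distinct lengths near $1/4$ for the others. For almost every point of the recession cone, the slits are disjoint. Collapsing the horizontal segments of the slit surface then gives a trivalent train track $\tau_0$, with one switch at the tip of each slit.

A \emph{shifted weight} on such a track is an integer function on the branches that satisfies
\[
v(\text{large branch})=v(\text{left branch})+v(\text{right branch})+k_c
\]
at the switch of each prong $c$. If positive, it defines a 1-manifold with $k_c$ endpoints at that switch, and so it has a type. Reading off numbers of strands identifies the positive shifted weights on $\tau_0$ with the integer points of a subpolyhedron of $P'$, on which each twist ranges over one period, up to bounded error. This identification is affine and preserves types. The recession cones of these subpolyhedra cover almost all of that of $P'$.

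For large $i$, we can also choose the long slits so that $x_i$ gives a positive shifted weight. Indeed, by our subdivision, the bottom of each cylinder has two prongs that are far apart for $x_i$, and one of them is far from the chosen top prong. It is therefore enough to count shifted weights on $\tau_0$.

\emph{Step 3: splitting.} Let $\cQ$ be the moduli space of marked half-translation spheres with the same cone angles as $q_0$, and with labeled vertical prongs. For almost every $q\in\cQ$, slits of the lengths chosen above define a trivalent track $\tau(q)$. The widths of its branches give an ordinary positive weight $x(q)$. Only finitely many abstract tracks occur. Every branch has height less than $2$, since its sides run along slits.

Near $q_0$ we have $\tau(q)=\tau_0$. There, period coordinates take the form $q=q(x,\xi)$, where the real part is $x=x(q)$ and the imaginary part $\xi$ determines the heights of the branches. Fix a small box $O\times H$ in these coordinates, with $H$ given total measure one. On weights, normalize volume so that the integer lattice has covolume one.

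Let $g_t$ stretch the horizontal direction by $e^t$ and shrink the vertical direction by $e^t$. The slits of $g_tq$ are those of $q$, prolonged by a factor of $e^t$. So for $q\in O\times H$, the track $\tau(g_tq)$ is obtained from $\tau_0$ by splits and shifts. Write $\gamma$ for this track together with the way it is carried by $\tau_0$, and $B_\gamma$ for the carrying matrix. Then $B_\gamma$ is an isomorphism between the lattices of integer weights, and
\[
B_\gamma\,x(g_tq)=e^t\,x(q).
\]

There is also a bijection $A_\gamma$ between the sets of shifted weights. It applies $B_\gamma$ and then adds $k_c$ strands along the prolongation of each slit $c$. It preserves positivity and type. The bound on heights gives
\begin{equation}\label{eq:bounds}
\|B_\gamma\|=O(e^t),\qquad |A_\gamma v-B_\gamma v|=O(e^t).
\end{equation}
For fixed $\xi$ and $t$, the map $(\gamma,v)\mapsto A_\gamma v$ is injective on positive $v$. To see this, note that each prolonged slit follows the strand of $A_\gamma v$ beside it, for a length prescribed by $t$. These strands determine the routes of the slits and their relative order, and hence determine $\gamma$.

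\emph{Step 4: counting.} For each abstract track obtained by splitting $\tau_0$, choose a rounding map $\rho$ from real weights to shifted weights. We require that $\rho$ moves points a bounded distance and that its fibers are the translates of a fundamental parallelepiped for the lattice. For a type $T$ and $R\ge1$, let $\cQ_T(R)$ be the set of $q$ for which $\rho(R\,x(q))$ is positive and has type $T$.

Put $n=Re^t$ and fix $\xi\in H$. To each $x\in O$ with $g_tq(x,\xi)\in\cQ_T(R)$, assign the shifted weight
\[
A_\gamma\,\rho\big(B_\gamma^{-1}(nx)\big)
\]
on $\tau_0$. It has type $T$, and by \eqref{eq:bounds} it lies within $O(n/R)$ of $nx$. By injectivity, the points $nx$ that give any one value have volume at most one. So the number of positive shifted weights of type $T$ within $O(n/R)$ of $nO$ is at least
\begin{equation}\label{eq:lower}
n^d\,\vol\{x\in O : g_tq(x,\xi)\in\cQ_T(R)\}.
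\end{equation}

A finite cover of $\mathrm{SL}_2(\R)$ acts on $\cQ$, preserving Lebesgue measure in period coordinates. The surfaces of area at most a given constant have finite measure, by Masur and Veech \cite{Mas,Vee}. The Howe--Moore theorem \cite{HM} says that on the orthogonal complement of the invariant functions, matrix coefficients of this action vanish at infinity.

Let $\psi\ge0$ be the projection of the indicator function of $O\times H$ to the invariant functions. As $t\to\infty$, the average over $\xi$ of the volume in \eqref{eq:lower} tends to $\int_{\cQ_T(R)}\psi$. Moreover,
\[
\lim_{R\to\infty}\ \sum_T\int_{\cQ_T(R)}\psi=\int\psi=\vol(O),
\]
because $\rho(R\,x(q))$ is positive once $R$ is large.

Let $N_T(n)$ be the number of shifted weights of type $T$ in $nO$, after translating by a fixed shifted weight. Letting $n\to\infty$ and then $R\to\infty$ in \eqref{eq:lower} gives
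\[
\sum_T\liminf_{n\to\infty}\frac{N_T(n)}{n^d}\ \ge\ \vol(O)\ =\ \lim_{n\to\infty}\sum_T\frac{N_T(n)}{n^d}.
\]
Hence each $N_T(n)/n^d$ converges. Since $O$ was an arbitrary small box, the measures converge.

Finally, let $v$ be the positive shifted weight given by some $x_i$, and let $T$ be its type. We may choose $\rho$ to equal $v$ near $x(q_0)$, and then choose $O\times H$ inside $\cQ_T(1)$. We have $\int_{O\times H}\psi=\|\psi\|_2^2>0$. So \eqref{eq:lower}, with $R=1$, gives at least a positive multiple of $n^d$ points of type $T$ and norm $O(n)$. The limit measure for $T$ is therefore nonzero.
\end{proof}

\subsection{Generic weights}
It remains to treat flexible systems, which we do by examining a neighborhood of each generic weight.

\begin{proof}[Proof of Theorem~\ref{thm:flexible}]
The measures \eqref{eq:good} for $C_X$ are bounded by those for the whole lattice, and almost every weight is generic. So it suffices to prove that they converge near each generic $w$, and that the limit is nonzero if some generic $w$ is minimal. If $w$ is not minimal, then by Section~\ref{sec:blocks} all large integer weights projectively near $w$ are disconnected. So assume that $w$ is minimal.

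\emph{Case 1: $w$ has a vortex.} Shrink $I$ slightly so that its endpoints are accessible. By recurrence, we can cut the edges into finitely many intervals and carry each into $I$ by a word, using the identity on $I$. Conjugating the bands by these words gives finitely many partial isometries of $I$ that generate the leaf relation there. Since $w$ is generic, this remains true for nearby weights.

Let $G$ be the group of formal maps $t\mapsto\pm t+r$, with $r$ an integral functional, generated by these isometries together with $f$ and $g$. It contains a reflection. Otherwise the points of $I$ would be monotone, and the real-valued function $\phi$ of Lemma~\ref{lem:monotone} would contradict minimality. By \eqref{eq:parity}, all the $r$ are even. So the translations in $G$ form a group $2L$, where $L\subset\operatorname{Hom}(\Lambda_X,\Z)$ has rank at least two.

Let $x$ be a large integer weight projectively near $w$. If $x$ is connected, then $G$ acts transitively on the unit intervals of $I$, which forces $L(x)=\Z$. Conversely, suppose that $L(x)=\Z$ and that $\gcd(p(x),q(x))$ is smaller than the lengths of the domains of our partial isometries. The vortex identifies all points of $I$ that are congruent modulo this gcd, and each partial isometry acts on the whole quotient. So $x$ is connected.

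The condition on the gcd holds on a set of density one, as $p$ and $q$ are independent. By the usual sieve for primitive vectors, connected weights near $w$ therefore have density
\[
\prod_{k\text{ prime}}\big(1-k^{-r_k}\big),
\]
where $r_k$ is the dimension of the image of $L$ in $\operatorname{Hom}(\Lambda_X,\Z/k)$. We have $r_k\ge2$ for all but finitely many $k$. So the product is positive provided that $L(x')=\Z$ for some $x'\in\Lambda_X$.

To find $x'$, take integer weights $x$ tending projectively to $w$ with $\gcd(p(x),q(x))$ bounded, and let $x'$ be a component of $x$. It meets $I$ in a periodic set of bounded period, so $x'=\kappa x+O(1)$ with $\kappa$ bounded below. Thus $x'$ is a large connected weight projectively near $w$, and $L(x')=\Z$.

\emph{Case 2: $w$ has no vortex.} Apply Lemma~\ref{lem:oneequation} with $Y=X$ and with integer weights tending projectively to $w$. As $w$ is generic, the refinement has the same weight space and no short edges. So it consists of one equation $\alpha=\beta$. Say $e$ occurs $a(e)$ times in $\alpha$ and $b(e)$ times in $\beta$. The relation \eqref{eq:euler} holds on the whole weight space, so for some constant $\lambda$,
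\[
a(e)+b(e)-2=\lambda\,\big(a(e)-b(e)\big)\quad\text{for all }e.
\]

Suppose some edge occurs only once, say in $\beta$. Then $\lambda=1$, so $\beta$ crosses every edge exactly once. Since the leaves are trees, $\alpha$ and $\beta$ cannot begin with the same edge or end with the same edge. Hence $\Gamma$ has no vertex of valence one. By acyclicity $H_1(\Gamma)$ is cyclic, so $\Gamma$ is a circle and $\beta$ goes around it once. Then $\alpha$ begins with the reverse of the last edge of $\beta$, and ends with the reverse of its first edge. The two ends of the equation now form a cycle in a leaf, which is a contradiction.

So every edge occurs exactly twice, by \eqref{eq:euler}, and Lemma~\ref{lem:minimal} provides an annulus. The leaves are lines that cross it with bounded gaps, so we can collapse everything else. This gives a refinement $X'$ consisting of one annulus in which every edge occurs twice, and $w$ lies in the interior of $C_{X'}$.

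Take integer weights tending projectively to $w$, and choose a component of each. By recurrence, these connected weights tend to infinity on every edge. Theorem~\ref{thm:planar}, with no fixed edges, now shows that $C_{X'}$ is good. This gives both convergence near $w$ and a nonzero limit.
\end{proof}

\subsection{Whither the homological hypothesis}\label{sec:whither}
Conjecture 8.9 of \cite{DGR} assumes only that $M$ has no closed nonorientable essential surface, and we have not proved it in that generality. One should not expect a statement like Theorem~\ref{thm:systems} for all systems of isometries. For example, Magee \cite{Mag} shows that the number of one-sided simple closed geodesics on a thrice-punctured projective plane grows with a non-integer exponent.

Our proof also does not cover the case where $H_1(\partial M)\to H_1(M)$ is onto only with $\Z/2$ coefficients. The obstacle is \eqref{eq:sides}. With odd torsion, $\beta$ can be a proper multiple of a generator, and the monotone points in Lemma~\ref{lem:annulus} need not lie in a single gap.

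Finally, the polyhedra in Theorem~\ref{thm:structure} are found by a compactness argument. We therefore obtain neither an error term in Theorem~\ref{thm:main} nor an algorithm for computing $s$ and $c$.

\begin{thebibliography}{DGZZ}
\small
\bibitem[AHT]{AHT} I. Agol, J. Hass, and W. Thurston, The computational complexity of knot genus and spanning area, \emph{Trans. Amer. Math. Soc.} 358 (2006), 3821--3850.
\bibitem[Bas]{Bas} B. Basilio, The number of closed essential surfaces in Montesinos knots with four rational tangles, arXiv:2204.01789.
\bibitem[BF]{BF} M. Bestvina and M. Feighn, Stable actions of groups on real trees, \emph{Invent. Math.} 121 (1995), 287--321.
\bibitem[DGZZ]{DGZZ} V. Delecroix, E. Goujard, P. Zograf, and A. Zorich, Square-tiled surfaces of fixed combinatorial type: equidistribution, counting, volumes of the ambient strata, arXiv:1612.08374.
\bibitem[DGR]{DGR} N. M. Dunfield, S. Garoufalidis, and J. H. Rubinstein, Counting essential surfaces in 3-manifolds, \emph{Invent. Math.} 228 (2022), 717--775.
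\bibitem[Ell]{Ell} B. Ellefsen, Growth rate of essential surfaces via measured laminations, arXiv:2608.08833.
\bibitem[ES]{ES} V. Erlandsson and J. Souto, Mirzakhani's curve counting: from simple to all, arXiv:1904.05091.
\bibitem[Gab]{Gab} D. Gaboriau, G\'en\'erateurs ind\'ependants pour les syst\`emes d'isom\'etries de dimension un, \emph{Ann. Inst. Fourier} 47 (1997), 101--122.
\bibitem[GLP]{GLP} D. Gaboriau, G. Levitt, and F. Paulin, Pseudogroups of isometries of $\R$ and Rips' theorem on free actions on $\R$-trees, \emph{Israel J. Math.} 87 (1994), 403--428.
\bibitem[HM]{HM} R. Howe and C. Moore, Asymptotic properties of unitary representations, \emph{J. Funct. Anal.} 32 (1979), 72--96.
\bibitem[Kea]{Kea} M. Keane, Interval exchange transformations, \emph{Math. Z.} 141 (1975), 25--31.
\bibitem[LT]{LT} M. Lackenby and A. Tsvietkova, Polynomially many surfaces of fixed Euler characteristic in a hyperbolic 3-manifold, arXiv:2603.03716.
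\bibitem[Lee1]{Lee1} C. Lee, Essential surfaces in the exterior of K13n586, arXiv:2110.10231.
\bibitem[Lee2]{Lee2} C. Lee, A computational approach to counting the number of components of surfaces, arXiv:2612.05005.
\bibitem[Mag]{Mag} M. Magee, Counting one-sided simple closed geodesics on Fuchsian thrice punctured projective planes, \emph{Int. Math. Res. Not.} (2020).
\bibitem[Mak]{Mak} G. S. Makanin, Equations in a free group, \emph{Izv. Akad. Nauk SSSR Ser. Mat.} 46 (1982), 1199--1273.
\bibitem[Mas]{Mas} H. Masur, Interval exchange transformations and measured foliations, \emph{Ann. of Math.} 115 (1982), 169--200.
\bibitem[Mir]{Mir} M. Mirzakhani, Growth of the number of simple closed geodesics on hyperbolic surfaces, \emph{Ann. of Math.} 168 (2008), 97--125.
\bibitem[Tol]{Tol} J. L. Tollefson, Isotopy classes of incompressible surfaces in irreducible 3-manifolds, \emph{Osaka J. Math.} 32 (1995), 1087--1111.
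\bibitem[Vee]{Vee} W. A. Veech, The Teichm\"uller geodesic flow, \emph{Ann. of Math.} 124 (1986), 441--530.
\end{thebibliography}

\end{document}
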